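\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{question}[subsection]{Question}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\HH{\mathbf{H}}
\def\II{\mathbf{I}}
\def\UU{\mathsf{U}}
\def\eps{\varepsilon}
\def\wt{\widetilde}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title[The polynomial Freiman--Ruzsa conjecture]{The polynomial Freiman--Ruzsa conjecture in an arbitrary abelian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be a finite subset of an abelian group with $|A+A| \leq K|A|$, where $K \geq 2$. We show that $A$ is covered by $K^{O(1)}$ translates of a convex coset progression of dimension $O(\log K)$ and size $K^{O(1)}|A|$. This is the polynomial Freiman--Ruzsa conjecture. The result is new even for sets of integers.
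\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a finite non-empty subset of an abelian group $G$, and suppose that $|A+A| \leq K|A|$. Freiman \cite{freiman} described such sets when $G=\Z$, and Green and Ruzsa \cite{gr} did so for every $G$. Our purpose is to give a description which loses only a power of $K$.

A \emph{convex coset progression} of dimension $D$ is a set
\[ P = H+\phi(Q \cap \Z^D), \]
where $H \leq G$ is a finite subgroup, $\phi:\Z^D \to G$ is a homomorphism and $Q \subseteq \R^D$ is a symmetric convex body. Its \emph{size} is $|H||Q \cap \Z^D|$, which is at least $|P|$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. If $A \subseteq G$ satisfies $|A+A| \leq K|A|$, where $K \geq 2$, then $A$ is covered by at most $K^C$ translates of a convex coset progression of dimension at most $C\log K$ and size at most $K^C|A|$.
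\end{theorem}

Any set satisfying the conclusion has doubling $K^{O(1)}$, so only the value of $C$ can be improved. Convex bodies cannot be replaced by boxes, as Lovett and Regev \cite{lr} showed. Equivalent forms of the statement for $G=\Z$ are discussed by Manners \cite{manners}.

To compare earlier results, replace $C \log K$ and $K^C$ in the theorem by $f(K)$ and $e^{f(K)}$. Building on work of Ruzsa \cite{ruzsa} and Chang \cite{chang}, Green and Ruzsa obtained $f(K)=K^{4+o(1)}$. After an advance of Schoen \cite{schoen}, Sanders \cite{sanders1} reached a power of $\log K$, and with an argument of Konyagin he obtained $\log^{3+o(1)}K$ \cite{sanders2}. Gowers, Green, Manners and Tao \cite{ggmt,ggmt2} proved the theorem for groups of bounded torsion, with $C$ depending on the torsion. For general groups, and for $\Z$, the best bound was Raghavan's $O(\log K\log\log K)$ \cite{raghavan}.

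We need some terminology to describe the proof. Group-valued random variables take finitely many values and may carry \emph{side information}, which is an arbitrary further random variable. Independent copies have independent side information. Every entropy $\HH$ and mutual information $\II$ is understood to be conditional on the side information of all the variables involved. Thus a variable is in effect a random probability measure, and inequalities for ordinary variables may be applied to each value of that measure and then averaged.

We write $W^{*k}$ for a sum of $k$ independent copies of $W$, while $2W$ is the dilate, and $\UU_A$ is uniform on $A$. With all summands independent, define
\[ \ell(Y;W)=\HH(Y+W)-\HH(W), \qquad \ind(W,Y)=\HH(W+2Y)-\HH(Y). \]
When $\ell(Y;W)$ is small we say that $W$ \emph{absorbs} $Y$. Given a variable $X$, put
\[ S_n=X^{*n}+(-X)^{*n}, \qquad T_B(W)=W_0+2W_1+\dots+2^{B-1}W_{B-1}, \]
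the $W_b$ being independent copies of $W$. Call $X$ \emph{regular} if
\[ \ell(X^{*2};N^{*2}) \leq 1.001\,\ell(X;N) \quad \text{for every variable } N. \]

If $X$ is a wide discrete Gaussian on $\Z^D$ and $n$ is much larger than $m$, then $\ind(S_m,S_n)$ is close to $D\log 2$. If the lattice is wrapped around a finite group, the index falls to zero as $n$ grows. The main task is to undo this wrapping when no lattice is known in advance. There are four steps.

\medskip\noindent\textbf{Step 1} (Recovering a vector space). A structure which is an $\F_2$-vector space up to errors of small entropy is close to a true one.

\medskip\noindent\textbf{Step 2} (Sums and dilates). If $X$ is regular then $S_n$ is absorbed by $O(\log n)$ dilates of a much shorter sum.

\medskip\noindent\textbf{Step 3} (Finding a good model). Step 1, applied to ``$S_m$ modulo $2S_n$'', unwraps the group by a factor of two. In an optimal cover the index therefore hardly falls.

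\medskip\noindent\textbf{Step 4} (Covering). In this cover we count the lattice points of a $p$-convex hull through their binary expansions, and then replace the hull by an ellipsoid.

\medskip
The outcome of Step 3 is the following statement. Here $d_0$ and $t_0$ are large absolute constants.

\begin{proposition}[Good models]\label{model}
Let $d=\max(\log K,d_0)$. There are a finitely generated abelian group $G'$, a homomorphism $\pi:G' \to G$ and a regular variable $X$ in $G'$ such that
\begin{equation}\label{close} \ell(X;X)+\ell(\UU_A;\pi X)+\ell(\pi X;\UU_A) \leq Cd \end{equation}
and
\begin{equation}\label{stable} \ind(S_m,S_{2^t}) \leq \ind(S_m,S_{2^{t'}})+Cd/t^2 \end{equation}
whenever $t,t'$ are powers of two, $t_0 \leq t \leq t' \leq \log^2 d$ and $m \leq t^{200}$.
\end{proposition}

Steps 1 to 4 occupy \S\S\ref{sec2}--\ref{sec5}. The device of minimising a penalised entropic doubling is taken from \cite{ggmt}, and its use to control iterated sums from \cite{raghavan}.

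\medskip\noindent\textit{Notation and Tools.} The letters $C,c$ denote positive absolute constants which may change from line to line. We omit integer parts where they do not matter. The following facts come from the identity $\ell(Y;W)=\II(Y;Y+W)$, data processing and the chain rule.

\begin{itemize}
\item[(L1)] $\ell(Y;W)$ increases when an independent summand is added to $Y$. It decreases when one is added to $W$, when a homomorphism is applied to both variables, and when $Y$ is given more side information.
\item[(L2)] For independent $Y,Y',W$ we have $\ell(Y+Y';W) \leq \ell(Y;W)+\ell(Y';W)$ and $\ell(Y;W) \leq \ell(Y;Y')+\ell(Y';W)$.
\item[(L3)] If the $W_i$ are independent and the $Y_i$ have any joint law, then $\ell(\sum Y_i;\sum W_i) \leq \sum \ell(Y_i;W_i)$.
\item[(L4)] Giving $W$ further side information $U$ increases $\ell(Y;W)$ by an amount between $0$ and $\II(W;U)$.
\end{itemize}

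In particular $\HH(W^{*k})$ is concave in $k$. We also have the sum-difference inequality $\ell(-X;X) \leq 3\ell(X;X)$ \cite{tao}. Since $\ind(W,Y)=\ell(W;2Y)-\HH(Y \mid 2Y)$, and the last entropy increases under convolution,
\begin{equation}\label{indmono} \ind(W,Y) \geq \ind(W,Y+Y') \geq \ind(W,Y')-\ell(Y;Y'). \end{equation}
By (L3) we have $\ind(W,W) \leq 3\ell(W;W)$, and so
\begin{equation}\label{digits} \HH(T_B(W)) \leq \HH(W)+3B\,\ell(W;W). \end{equation}

We quote two results. The first is \cite[Theorems 1.8 and 1.3]{ggmt}. To allow side information in (a), apply the theorem to one value of the random measure and use the Ruzsa triangle inequality.

\begin{proposition}[\cite{ggmt}]\label{pfr}
\emph{(a)} If $\xi$ is a variable in a finite $\F_2$-vector space, there is a subspace $F$ with $\ell(\xi;\UU_F)+\ell(\UU_F;\xi) \leq C\ell(\xi;\xi)$. In particular $\HH(\xi \bmod F)$ and $\big|\log|F|-\HH(\xi)\big|$ are at most $C\ell(\xi;\xi)$.

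\emph{(b)} A finite subset of $\Z^n$ with doubling at most $K$ has a subset of density at least $K^{-C}$ and affine dimension at most $C\log K$.
\end{proposition}

\begin{proposition}[\cite{bbp}]\label{mell}
Let $0<p \leq 1$ and let $Q$ be the unit ball of a $p$-norm on $\R^D$. There is a centred ellipsoid $\mathcal{E}$ such that each of $Q,\mathcal{E}$ is covered by $C_p^D$ translates of the other, where $C_p$ depends only on $p$.
\end{proposition}

\section{Approximately affine colourings.}\label{sec2}

A \emph{colouring} is a random function $X$ from a finite $\F_2$-vector space $E$ to a finite set. It may carry side information. Let $v,v_1,v_2,v_3$ be uniform points of $E$, independent of each other and of everything else, and put $v_4=v_1+v_2+v_3$. We do not condition on these points. The \emph{size} of $X$ is $\HH(X(v))$, and its \emph{defect} is
\[ \HH\big(X(v_4) \mid X(v_1),X(v_2),X(v_3)\big). \]

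A \emph{linearisation} of $X$ consists of a random affine map $L$ from $E$ to a finite $\F_2$-vector space, a random variable $\Xi$, and an event $\mathcal{S}$, all jointly distributed with $X$ and its side information. We require that $\mathcal{S}$ is determined by $\Xi$, that $\mathbb{P}(\mathcal{S}) \geq 1/2$, and that $L=0$ off $\mathcal{S}$. The \emph{cost} of the linearisation is $\II(\Xi;X)$, and its \emph{error} is
\[ \mathbb{P}(\mathcal{S})\big\{\HH(X(v) \mid L(v),\Xi,\mathcal{S})+\HH(L(v) \mid X(v),\Xi,\mathcal{S})\big\}. \]

\begin{proposition}\label{lin}
Let $1 \leq \kappa \leq d$. A colouring of size at most $d$ and defect at most $\kappa$ has a linearisation with error $O(\kappa+\sqrt d)$ and cost $O(d^2/\kappa)$.
\end{proposition}

Without the bound on the cost one could take $\Xi=X$ and use Proposition \ref{pfr}(a). The point is that the dictionary between colours and vectors depends very little on $X$. A related problem for non-abelian groups was studied by Gowers and Long \cite{gl}.

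We begin with two lemmas from information theory. The first is a form of the Poisson functional representation and matching lemmas \cite{le,la}. The channel in it may depend on side information.

\begin{lemma}\label{fr}
Let $p(y|x)$ be a channel between finite sets. There is a function $q$, depending on a random seed $\omega$, such that $q(x)$ has law $p(\cdot|x)$ for each $x$, and
\[ \HH(q(x) \mid U,\omega) \leq 2\,\II(x;q(x) \mid U)+2 \]
for every random pair $(x,U)$ independent of $\omega$.
\end{lemma}

\begin{proof}
Let the $\omega_y$ be independent exponential variables of mean one, and let $q(x)$ minimise $\omega_y/p(y|x)$. Let $\rho$ be the rank of $q(x)$ when the $y$ are ordered by $\omega_y/p(y|U)$. Condition on $x$, $U$ and $q(x)=y$. The minimum $\mu$ is exponential of mean one, and so are the variables $\omega_{y'}-\mu p(y'|x)$ with $y' \neq y$, independently of $\mu$. Hence $y'$ precedes $y$ with probability at most $p(y'|U)p(y|x)/p(y|U)$, and $\E\rho \leq 1+p(y|x)/p(y|U)$. Removing the conditioning, Jensen's inequality gives $\E\log\rho \leq \II(x;q(x) \mid U)+\log 2$. Finally $\HH(\rho) \leq 2\E\log\rho+\log(\pi^2/6)$, and $\rho,U,\omega$ determine $q(x)$.
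\end{proof}

The second is a one-shot extraction of common information, in the manner of Ahlswede and K\"orner \cite{ak}. It uses the elementary inequality
\begin{equation}\label{common} \HH(Q \mid U) \leq \II(A_1;A_2 \mid U)+\HH(Q \mid A_1)+\HH(Q \mid A_2). \end{equation}

\begin{lemma}\label{ak}
Let $k \geq 3$, and suppose that $\II(A_i;A_j \mid A_l) \leq \eps$ for all distinct $i,j,l \leq k$. After an independent seed is added to the side information, there is a function $Q=q(A_1,A_2)$ such that $|\HH(Q)-\II(A_1;A_2)|$ and all the $\HH(Q \mid A_i)$ are $O(\eps+1)$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{fr} to the channel from $(A_1,A_2)$ to $A_3$. This bounds $\HH(Q \mid A_1)$ and $\HH(Q \mid A_2)$, and \eqref{common} gives the other upper bounds. Also $\HH(Q) \geq \II(A_1,A_2;A_3) \geq \II(A_1;A_2)-\eps$.
\end{proof}

Let $\Lambda:\F_2^{\infty} \to E$ be a uniformly random affine map, on which we do not condition. Write $X_x=X(\Lambda x)$ and $X_S=(X_x)_{x \in S}$. The law of this process is invariant under affine automorphisms of $\F_2^\infty$. Put $h=\HH(X_0)$. Say that $X$ is \emph{$w$-generic} if $\HH(X_x \mid X_S) \geq h-\kappa$ whenever $S$ is an affine subspace of dimension at most $w$ and $x \notin S$.

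This can be arranged by pinning, as in \cite{montanari}. Reveal the colours on independent random $w$-dimensional affine subspaces, one after another, and stop when the next would lower the size by at most $\kappa$. The new side information has entropy $O_w(d^2/\kappa)$, and neither the size nor the defect increases.

The next lemma adds two copies of a colouring. The sum is located as a common point of several lines, as in the entropic Desargues theorem (see \cite{yashfe}). In this lemma and the one after it, $X$ has size at most $d$ and defect at most $\kappa$, with $1 \leq \kappa \leq d$.

\begin{lemma}\label{double}
There is a colouring $Z$ of size at most $d+C\kappa$ and defect at most $C\kappa$ with the following property. If $Z$ has a linearisation with error $\Delta$ and cost $J$, then $X$ has one with error at most $\Delta+C\kappa$ and cost at most $J/2+Cd^2/\kappa$.
\end{lemma}

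\begin{proof}
Make $X$ $10$-generic. Let $W=\langle w_1,w_2,w_3\rangle$ have dimension three, and put $w_4=w_1+w_2+w_3$. Let $(X',\Lambda')$ be a copy of $(X,\Lambda)$ which is conditionally independent of it given $X_W=X'_W$ and the side information. Add $X_0$ to the side information. If $S$ is linearly independent and $S'$ is linearly independent modulo $W$, then
\begin{equation}\label{glue} \HH(X_S,X'_{S'}) \geq (|S|+|S'|)(h-\kappa), \end{equation}
and likewise with the copies exchanged.

For $x \notin W$ and $w \in W$ put $A_w(x)=(X_{x+w},X'_{x+w})$. Two uses of the defect recover $X_{w+w'}$, and then $X'_{x+w'}$, from $A_w(x)$ and $X_{x+w'}$. With \eqref{glue}, this shows that any $k \leq 3$ of the $A_w(x)$ have joint entropy $(k+1)h+O(\kappa)$. Lemma \ref{ak} gives $Z_x=q(A_0(x),A_{w_1}(x))$ with
\[ \HH(Z_x)=h+O(\kappa), \qquad \HH(Z_x \mid A_w(x))=O(\kappa) \quad (w \in W). \]
Use the same $q$ for all $x$. Then $Z_x$ is the value at $(\Lambda x,\Lambda'x)$ of a colouring $Z$ of $E \oplus E$.

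By \eqref{glue} we have $\HH(X'_x \mid A_{w_1}(x)) \geq h-O(\kappa)$, so $\HH(Z_x,X'_x) \geq 2h-O(\kappa)$. It follows that $\HH(X_x \mid Z_x,X'_x)=O(\kappa)$, and symmetrically for $X'_x$.

Let $x_1,x_2,x_3$ be linearly independent modulo $W$, with sum $x_4$. The last estimate and \eqref{glue} give $\HH(Z_{x_1},Z_{x_2},Z_{x_3}) \geq 3h-O(\kappa)$. The tuples $(A_0(x_i))_{i \leq 4}$ and $(A_{w_i}(x_i))_{i \leq 4}$ each have entropy at most $6h+2\kappa$, and together at least $9(h-\kappa)$. So \eqref{common} gives $\HH(Z_{x_1},\dots,Z_{x_4}) \leq 3h+O(\kappa)$, and the defect of $Z$ is $O(\kappa)$.

Take a linearisation $(L,\Xi,\mathcal{S})$ of $Z$, conditionally independent of everything else given $Z$ and its side information. Then
\[ \II(\Xi;X)+\II(\Xi;X') \leq J+\II(X;X') \leq J+8d. \]
By symmetry we may suppose that $\II(\Xi;X) \leq J/2+4d$. Choose $v' \in E$ uniformly and use the map $L(\cdot,v')$. Adjoin to $\Xi$ the colour $X'(v')$ and all the side information introduced above. This is the required linearisation of $X$.
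\end{proof}

We now reduce the defect. The saving comes from Lupanov's observation \cite{lupanov} that any $n$ vectors of $\F_2^n$ can be built from a basis with $O(n^2/\log n)$ additions. (Split the basis into blocks of length $\frac12\log_2 n$ and tabulate all sums within each block.)

\begin{lemma}\label{improve}
Let $\gamma>0$. There is a colouring $Q$ of size at most $d+O_\gamma(\kappa)$ and defect at most $\gamma\kappa+C$ with the following property. If $Q$ has a linearisation with error $\Delta$ and cost $J$, then $X$ has one with error at most $\Delta+O_\gamma(\kappa)$ and cost at most $J+O_\gamma(d^2/\kappa)$.
\end{lemma}

\begin{proof}
Let $n=2n'+1$ be large in terms of $\gamma$, and put $\eps=\kappa/\log n$. Implied constants without a subscript do not depend on $n$. Make $X$ $w$-generic, with $w$ large enough in terms of $n$ to cover every configuration below.

Let $V_j=\langle e_1,\dots,e_j\rangle$, choose $g \in \mathrm{GL}(V_n)$ uniformly, and put
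\[ T=(g,X_0,X_{ge_1},\dots,X_{ge_n}), \qquad \Phi(j,k)=\HH(T \mid X_{z+V_j+W}). \]
Here $\dim W=k$, $z \neq 0$, and the sum $V_n+W+\langle z\rangle$ is direct. Since $g$ is uniform, any $j$-dimensional subspace of $V_n$ gives the same value as $V_j$. We claim that
\begin{equation}\label{phi} \Phi(j,k)=\log|\mathrm{GL}(V_n)|+(n+1-j)h+O(\eps n^2). \end{equation}
The lower bound follows from genericity. For the upper bound, reveal $g$, $X_0$ and $X_{e_{j+1}},\dots,X_{e_n}$. For $i \leq j$ obtain $X_{e_i}$ from $X_0,X_z,X_{z+e_i}$, and then apply Lupanov's bound. Each addition costs at most $\kappa$.

The function $\Phi$ decreases with $k$. By \eqref{phi} and the pigeonhole principle there is $k_1=O_n(1)$ such that $\Phi(j,k)$ is within $\eps$ of $\Phi_j:=\Phi(j,k_1)$ for all $j$ and all $k \in [k_1,k_1+8^{n+k_1}]$.

Fix $j \leq n-3$. Take $W_1,W_0$ of dimensions $k_1,k_0$, with $V_n+W_1+W_0+\langle z\rangle$ direct, and put
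\[ U=V_j+W_1, \qquad a(y)=X_{y+U}, \qquad D=X_{z+U+W_0}. \]
Call points \emph{free} if they are linearly independent modulo $\langle z\rangle+U+W_0$. Let $y_1,y_2,y_3$ be free, with sum $y_4$. The quantities
\[ \alpha=\HH(a(y_1) \mid D) \qquad \text{and} \qquad \HH(a(y_1),\dots,a(y_4) \mid D) \]
decrease with $k_0$, and lie within $O(|U|\kappa)$ of $h$ and $3h$ respectively. Choose $k_0=O(|U|\log n)$ so that neither drops by more than $\eps$ when $k_0$ is increased by three. Then, given $D$, two parallelograms of blocks $a(y)$ generated by six free points have mutual information at most $\eps$. Also, if $\mathbf{a}$ consists of the blocks at $k \leq 3$ free points, then $\HH(\mathbf{a} \mid D)=k\alpha+O(\eps)$, and hence
\begin{equation}\label{blocks} \HH(\mathbf{a} \mid D,T)=k\alpha-\Phi_j+\HH(T \mid D,\mathbf{a})+O(\eps). \end{equation}

Let $x=x_1$, $x_2$, $x_3$ be linearly independent modulo $V_n+W_1+W_0+\langle z\rangle$, with sum $x_4$. Let $V'=\langle e_{j+1},e_{j+2},e_{j+3}\rangle$, and let $\mathbf{a}$ consist of $k \leq 3$ of the blocks $a(x+u)$, $u \in V'$. The direction of the affine hull of the points used in $(D,\mathbf{a})$ meets $V_n$ in dimension $j+k-1$. Therefore
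\[ \HH(T \mid D,\mathbf{a}) \geq \Phi_{j+k-1}-\eps. \]
If $k \leq 2$ then the points used in $\mathbf{a}$ form an affine subspace, so the left side is also at most $\Phi_{j+k-1}$.

From now on include $D$ and $T$ in the side information. Put $c_j=\Phi_j-\Phi_{j+1}$ and $s_j=c_{j+1}-c_j$. For three distinct blocks $a,a',a''$ of the form $a(x+u)$, equation \eqref{blocks} gives
\[ \II(a;a')=c_j+O(\eps), \qquad 0 \leq \II(a;a' \mid a'') \leq s_j+O(\eps). \]
In particular $s_j \geq -O(\eps)$ for every $j \leq n-3$. On the other hand, by \eqref{phi},
\[ \sum_{j=0}^{n-3}\min(j+1,n-2-j)\,s_j=2\Phi_{n'}-\Phi_0-\Phi_{2n'}=O(\eps n^2). \]
So we may choose $j$ with both $s_j$ and $s_{j+1}$ equal to $O(\eps)$.

Lemma \ref{ak} now gives $Q_x=q(a(x),a(x+e_{j+1}))$ with
\[ \HH(Q_x)=c_j+O(\eps+1), \qquad \HH(Q_x \mid a(x+u))=O(\eps+1) \quad (u \in V'). \]
Using the same $q$ at every point, we obtain a colouring $Q$ of $E$. By \eqref{blocks} the blocks $a(x_1),a(x_2),a(x_3)$ are independent up to $O(\eps)$, and so
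\[ \HH(Q_{x_1},Q_{x_2},Q_{x_3}) \geq 3c_j-O(\eps+1). \]
Put $u_i=e_{j+i}$ for $i \leq 3$, and $u_4=u_1+u_2+u_3$. The tuples $(a(x_i))_{i \leq 4}$ and $(a(x_i+u_i))_{i \leq 4}$ have mutual information at most $\eps$ given $D$. Conditioning on $T$ raises this by at most the information which they carry about $T$ given $D$, which is at most $\Phi_j-\Phi_{j+3}+\eps=3c_j+O(\eps)$. By \eqref{common}, $\HH(Q_{x_1},\dots,Q_{x_4}) \leq 3c_j+O(\eps+1)$. The defect of $Q$ is therefore $O(\eps+1)$, which is at most $\gamma\kappa+C$ for large $n$.

Finally $\HH(a(x) \mid X_x) \leq |U|\kappa$, since $D$ is known. So $\HH(Q_x \mid X_x)=O_n(\kappa)$. As $c_j \geq h-O_n(\kappa)$ by \eqref{phi}, we also have $\HH(X_x \mid Q_x)=O_n(\kappa)$. A linearisation of $Q$ thus becomes one of $X$ when the new side information is adjoined to $\Xi$.
\end{proof}

The iteration will end at the next lemma, whose cost is large.

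\begin{lemma}\label{base}
A colouring of size at most $d$ and defect $O(1)$, where $d \geq 1$, has a linearisation with error $O(\sqrt d)$ and cost $e^{O(\sqrt d)}$.
\end{lemma}

\begin{proof}
Assign code lengths $-\log p$ to a colour, and to a fourth corner given the other three, using the laws of $X(v)$ and $(X(v_i))_{i \leq 4}$ given the side information. Let $\mathcal{S}$ be the event that, for the realised function $f$, the two mean code lengths are at most four times their expectations. Then $\mathbb{P}(\mathcal{S}) \geq 1/2$. We work on $\mathcal{S}$, where these means are $O(d)$ and $O(1)$, and we bound entropies by expected code lengths.

For fixed $f$, let $\xi$ be $v$ with side information $f(v)$. Then $\ell(\xi;\xi)=O(1)$. Proposition \ref{pfr}(a) gives $F \leq E$ such that, for this $f$, each of $f(v)$ and $v \bmod F$ has entropy $O(1)$ given the other. Thus $n=\dim E/F=O(d)$. Choose uniformly an affine map $\sigma:\F_2^n \to E$ which is bijective modulo $F$, and define $L$ by $\sigma(L(v)) \in v+F$.

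Split the $n$ coordinates into $O(\sqrt d)$ blocks of length at most $\sqrt d$, and choose $u_0 \in E$ uniformly. Let $\Xi$ record $\mathcal{S}$, $n$, $L(u_0)$, the colours $f(\sigma y)$ for all $y$ supported on a single block, and the list of colours with frequency at least $e^{-\sqrt d}$ on $u_0+F$. Then $\HH(\Xi) \leq e^{O(\sqrt d)}$.

Put $y=L(v)+L(u_0)$ and $u=v+\sigma y+\sigma 0$. Then $u$ is uniform on $u_0+F$, and it is independent of $(\sigma,y)$. For distinct non-zero $y',y''$ the triple $(\sigma 0,\sigma y',\sigma y'')$ has density at most $8/3$ with respect to uniform measure on $E^3$. So, adding one block at a time, we encode $f(\sigma y)$ from $y$ and $\Xi$ at expected cost $O(\sqrt d)$.

By Markov's inequality, $f(u)$ is missing from the list with probability $O(d^{-1/2})$. If it is present, it costs $\sqrt d$. If not, encode $f(v_1)$, $f(v_2)$ and $f(u+v_1+v_2)$ for fresh $v_1,v_2$, and then encode $f(u)$ as a fourth corner. Each of the first three points is uniform and independent of $(u,u_0)$, so this adds $O(d \cdot d^{-1/2})+O(1)$ to the expected cost. Lastly $f(v)$ costs $O(1)$ given $f(\sigma 0),f(\sigma y),f(u)$; if $y=0$ then $v=u$.

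Hence $\HH(X(v) \mid L(v),\Xi)=O(\sqrt d)$ on $\mathcal{S}$. The reverse bound follows, because $\HH(L(v) \mid \Xi) \leq \HH(X(v) \mid \Xi)+O(1)$ on $\mathcal{S}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lin}]
A round consists of two applications of Lemma \ref{double} followed by one of Lemma \ref{improve}. If $\gamma$ is a small enough absolute constant, the defect after $i$ rounds is at most $\kappa_i=\max(2^{-i}\kappa,C)$. Perform $k=O(\sqrt d)$ rounds, during which all sizes remain $O(d)$, and then apply Lemma \ref{base}. Working backwards, we obtain a linearisation of $X$ with error $O(\sqrt d+\sum_{i<k}\kappa_i)=O(\kappa+\sqrt d)$. Its cost is at most
\[ 4^{-k}e^{O(\sqrt d)}+C\sum_{i<k}4^{-i}d^2/\kappa_i, \]
which is $O(d^2/\kappa)$ for a suitable choice of $k$.
\end{proof}

\section{Sums and dilates.}\label{sec3}

We first prove an asymmetric form of the entropic Balog--Szemer\'edi--Gowers lemma of \cite{tao}.

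\begin{lemma}\label{bsg}
Let $u,z$ be jointly distributed, let $\eps=\II(u;z)+\II(u;z+u)$, and let $k \geq 1$. There is a new coupling of $u$ and $z$, together with a variable $U$, such that $u$ and $z$ are independent given $U$, $\II(u;U) \leq \eps$, and
\[ \HH(z+u \mid U)-\HH(z \mid U) \leq \frac{\HH(z)-\HH(u)}{k}+Ck\eps. \]
\end{lemma}

\begin{proof}
Form a Markov chain $z_0,z_1,\dots,z_{2k}$ in which $(z_i,z_{i+1})$ has the law of $(z,z+u)$ for even $i$, and of $(z+u,z)$ for odd $i$. Put $u_i=z_{i+1}-z_i$ and $w_i=z_i-z_0$. The chain rule gives $\HH(z_0 \mid u_0,\dots,u_{i-1}) \geq \HH(z)-i\eps$. Since $\HH(z_i) \leq \HH(z)+\eps$, it follows that $\II(w_i;z_i) \leq (i+1)\eps$.

Given $z_i$, the variables $z_0$ and $u_i$ are independent. Therefore
\[ 0 \leq \HH(z_0-u_i \mid z_i)-\HH(z_0 \mid z_i) \leq \HH(w_{i+1})-\HH(w_i)+(i+1)\eps. \]
Sum over $1 \leq i<2k$, noting that $\HH(w_1)=\HH(u)$ and $\HH(w_{2k}) \leq \HH(z)+(2k+1)\eps$. For some odd $i$, the triple $(-u_i,z_0,z_i)$ has the properties required of $(u,z,U)$.
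\end{proof}

\begin{proposition}\label{key}
There is an absolute constant $C_1 \geq 1$ such that the following holds. Let $X$ be regular, with $\ell(X;X) \leq d$. If $n \geq m \geq 1$ and $B \geq C_1\log 2n$, then
\[ \ell(S_n;T_B(S_m)) \leq Cd\,m^{-1/50}\log 2n. \]
Consequently
\begin{equation}\label{growth} \HH(S_n) \leq \HH(X)+Cd\log 2n, \qquad \ell(S_1;S_n) \leq Cd\,\frac{\log 2n}{n}. \end{equation}
\end{proposition}

\begin{proof}
Apply regularity with $N=X^{*i}+W$ and sum over $i<n$. This gives $\ell(X^{*2n};W^{*2}) \leq 1.001\,\ell(X^{*n};W)$, and the same holds for $-X$. So, for every $W$ and every power of two $M$,
\begin{equation}\label{scale} \ell(S_{Mn};W^{*M}) \leq 2M^{1/500}\ell(S_n;W). \end{equation}
Taking $W=S_1$ and using concavity, we see that $\ell(S_M;S_M)$, $\HH(S_M)-\HH(S_1)$ and $M\ell(S_1;S_M)$ are all $O(dM^{1/500})$.

Suppose first that $m=r^4$, where $r$ is a power of $2^8$. We shall prove that
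\begin{equation}\label{square} \ell(S_{m^2};T_B(S_m)) \leq Cd\,m^{-1/50}, \qquad \text{where } 2^B=2r^{256}. \end{equation}
Let $W_{i,a}$, for $0 \leq i \leq 64$ and $1 \leq a \leq r$, be independent copies of $S_r$. Any linear combination of them with integer coefficients in $[0,2^B)$ has $\ell(\,\cdot\,;T_B(S_m)) \leq Cd/r$, by binary expansion, (L2) and (L3). By \eqref{digits} its entropy is at most $\HH(S_1)+h$, where $h=Cdr^{1/100}$.

Consider the forms
\[ u_{i,a}=W_{i,a}+\sum_{k<i}\sum_{b \leq r}\theta_{i,a,k,b}W_{k,b}. \]
The $\theta_{i,a,k,b}$ are independent uniform integers in $[0,r^{4i})$, and we condition on them throughout. The system is unitriangular. Hence any $s$ of the forms have joint entropy at least $s\HH(S_1)$, even given the $W_{i,a}$ with the remaining indices.

Let $\mathbf{u}_a=(u_{i,a})_i$ and $P_j=(\mathbf{u}_1,\dots,\mathbf{u}_j)$. By exchangeability $\HH(\mathbf{u}_{j+1} \mid P_j)$ decreases with $j$, and by the bounds just given it equals $65\HH(S_1)+O(h)$ for $j \leq r/2$. So there is $j \leq \sqrt r$ with
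\[ \II(\mathbf{u}_{j+1};\mathbf{u}_{j+2} \mid P_j) \leq Chr^{-1/2}. \]
Add $P_j$ to the side information. Each $u_{i,j+1}$ then has entropy $\HH(S_1)+O(h)$.

Let $u=u_{i,j+1}$ and $z=u_{i+1,j+2}$. Given all other coefficients, the laws of the coefficient vectors of $z$ and $z+u$ differ by $O(r^{-3})$ in total variation. For each fixed choice of coefficients, the entropy of such a form given $P_j$ is $\HH(S_1)+O(h\sqrt r)$. Thus $\HH(z+u) \leq \HH(z)+Chr^{-2}$, and
\[ \II(u;z)+\II(u;z+u) \leq Chr^{-1/2}. \]
Lemma \ref{bsg} with $k=r^{1/4}$ gives $U$ such that $\II(u;U) \leq Chr^{-1/2}$, and such that $\ell(u;z) \leq Chr^{-1/4}$ on average over the values of $U$ and the side information.

Put $M=r^{1/8}$ and $e_i=\ell(S_{M^i};u_{i,j+1})$. For each value of the conditioning, (L2) gives
\[ \ell(S_{M^{i+1}};z) \leq \ell(S_{M^{i+1}};u^{*M})+M\ell(u;z). \]
Apply \eqref{scale}, average, and use (L4) on both sides. The result is
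\[ e_{i+1} \leq 2M^{1/500}(e_i+Chr^{-1/2})+Chr^{-1/8}. \]
To start the recursion, note that $P_j$ carries information $O(jh)$ about the independent variables $W_{0,a}$ with $a>j$, by unitriangularity. It therefore carries $O(hr^{-1/2})$ about each, and $e_0 \leq Chr^{-1/2}$ by (L4). Hence
\[ e_{64} \leq Cd\,r^{8/500+1/100-1/8} \leq Cd\,m^{-1/50}. \]
Since $M^{64}=m^2$, we obtain \eqref{square} by forgetting $P_j$ and absorbing $u_{64,j+1}$ into $T_B(S_m)$.

For general $m$, let $m_0$ be the largest power of $2^{32}$ not exceeding $\max(m,2^{32})$, and put $m_{i+1}=m_i^2$. By (L2) and \eqref{square},
\[ \ell\big(T_b(S_{m_{i+1}});T_{b+C\log m_i}(S_{m_i})\big) \leq Cbd\,m_i^{-1/50}. \]
Chain these inequalities downwards from the first $i \geq 1$ with $m_i \geq n$. If $m<m_0$, finish with the trivial bound $\ell(T_b(S_{m_0});T_b(S_m)) \leq Cbd$. This proves the first assertion. The case $m=1$ and \eqref{digits} give \eqref{growth}.
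\end{proof}

\section{Finding a good model.}\label{sec4}

In this section we prove Proposition \ref{model}. We begin with a consequence of Proposition \ref{pfr}(a).

\begin{lemma}\label{subspace}
Let $\xi$ be a variable in a finite $\F_2$-vector space, and suppose that $\HH(\xi^{*M}) \leq h$, where $M \geq 2$. Then there is a subspace $F$ with $\log|F| \leq Ch\log M$ and $\HH(\xi \bmod F) \leq ChM^{-c}$.
\end{lemma}

\begin{proof}
Let $e_k=\HH(\xi^{*2^k} \bmod F)$ for $2^k \leq M$, and choose $F$ to minimise $\log|F|+5\sum_k e_k$. Comparison with $F=0$ bounds $|F|$. If $e_{k+1}<(1+c)e_k$, then Proposition \ref{pfr}(a) in the quotient halves $e_k$ while adding at most $2e_k$ to $\log|F|$. This contradicts minimality, so the $e_k$ grow geometrically.
\end{proof}

A \emph{lift} of a variable $X$ in a group $G$ is a variable $\wt X$ in $G \times V$, where $V$ is a finite $\F_2$-vector space, whose first coordinate has the same random law as $X$. The sums formed from $\wt X$ are written $\wt S_n$. For $\wt W=(W,L)$ and an independent variable $N$ in $G$, put
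\[ \alpha_N(\wt W)=\HH(L \mid W+N), \qquad \beta_N(\wt W)=\HH(W+N \mid L)-\HH(N). \]
Both are small when $L$ describes ``$W$ modulo $N$''. Both decrease when side information is added, and
\begin{equation}\label{ab} \ell(\wt W;N)=\ell(W;N)+\alpha_N(\wt W)=\HH(L)+\beta_N(\wt W). \end{equation}
For independent $\wt W,\wt W'$ we have
\begin{equation}\label{abmono} \alpha_N(\wt W) \leq \alpha_N(\wt W+\wt W') \leq \alpha_N(\wt W')+\ell(\wt W;\wt W'+N), \end{equation}
and the same for $\beta_N$. We call $N$ symmetric if $-N$ has the same random law.

\begin{lemma}\label{onestep}
Let $X$ be a variable and let $N,N'$ be symmetric. Let $R \leq h$ be large, and let $hR^{-1/64} \leq \kappa \leq h$. Suppose that
\begin{gather*}
\HH(S_R)-\HH(S_1) \leq h, \qquad \ell(S_R;N) \leq h, \qquad \ell(2S_R;N)+\ell(N;N') \leq h/R, \\
\ell(S_R;N)-\ell(S_R;N+N'^{*8}) \leq \kappa.
\end{gather*}
Then $X$ has a lift with $\alpha_N(\wt S_n)+\beta_N(\wt S_n) \leq C\kappa$ for all $n \leq R^{1/64}$.
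\end{lemma}

\begin{proof}
Put $r=R^{1/4}$ and let $b_0,\dots,b_r$ be independent copies of $S_r$. For $\theta \in \{0,1\}^r$, which we identify with $\F_2^r$, put $x_\theta=b_0+\sum\theta_ib_i$. Write $x$ for $x_\theta$ with $\theta$ uniform. For fixed $\theta$ this is a copy of some $S_n$ with $n \leq r(r+1)$, and $\HH(\theta) \leq r$. By concavity and (L2), therefore,
\begin{equation}\label{small} \ell(\pm x;S_{R/2})+\ell(\pm 2x;N') \leq Ch/r \leq C\kappa. \end{equation}

Suppose that $U=x+e$, where $e$ is a sum of at most four variables, each distributed as $N$ or $2x$, with any joint law. We claim that, for a fresh copy of $N$,
\begin{equation}\label{thin} \II(x;x+N \mid U) \leq C\kappa. \end{equation}
Let $(x',e')$ be a conditionally independent copy of $(x,e)$ given $U$, and put $\zeta=x-x'=e'-e$. The left side of \eqref{thin} is at most $\ell(\zeta;N)$. Write $N''=N'^{*8}$. By (L3) and \eqref{small}, both $\ell(\zeta;S_R)$ and $\ell(\zeta;N'')$ are $O(\kappa)$. By (L1),
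\begin{align*}
\HH(\zeta+N) &\leq \HH(\zeta+N+N'')+\HH(\zeta+S_R+N)-\HH(\zeta+S_R+N+N'') \\
&\leq \HH(N+N'')+\HH(S_R+N)-\HH(S_R+N+N'')+C\kappa.
\end{align*}
The last hypothesis now gives \eqref{thin}.

Apply Lemma \ref{fr} to the channel $x \mapsto x+N$, adding the seed and the side information of this copy of $N$ to the conditioning. The colouring $\theta \mapsto q(x_\theta)$ has size $O(h)$. At the corners of a random parallelogram we have $x_1+x_2+x_3=x_4+2x_\vartheta$, where $\vartheta$ is the coordinatewise majority of the first three points and is uniform. Put $U=\sum_{i \leq 3}(x_i+N_i)$, with fresh copies $N_i$. Then
\[ \HH(q(x_4) \mid q(x_1),q(x_2),q(x_3)) \leq \HH(q(x_4) \mid U)+\sum_{i \leq 3}\II(x_i;x_i+N_i \mid q(x_i)), \]
which is $O(\kappa)$ by Lemma \ref{fr} and \eqref{thin}. In the same way $\HH(q(x) \mid x+N)=O(\kappa)$.

Put $s=\sqrt r$. Proposition \ref{lin} gives a linearisation $(L,\Xi,\mathcal{S})$ with error $O(\kappa)$ and cost $O(sh)$. We take it conditionally independent of the $b_i$ given the colouring. Let $\wt x=(x_\theta,L(\theta))$. Given $\Xi$, on the event $\mathcal{S}$, the preceding estimates show that
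\begin{equation}\label{abx} \alpha_N(\wt x)+\beta_N(\wt x) \leq C\kappa. \end{equation}

It remains to pass from $\wt x$ to independent copies of a lift of $X$. Relabel the indices $1,\dots,r$ by a random permutation, on which we condition. Let $\wt b_i=(b_i,L(e_i)-L(0))$ and $\Xi_j=(\Xi,\wt b_1,\dots,\wt b_j)$. Since $\HH(L(\theta) \mid \Xi)=O(h)$, each second coordinate has entropy $O(h)$ given $\Xi$. So for $j \leq s$ we have
\[ \II(\Xi_j;b_0,b_{j+1},\dots,b_r) \leq Csh, \qquad \text{and hence} \qquad \II(\Xi_j;b_{j+1}) \leq Ch/s. \]
Given $\Xi_s$ and $\theta$, the $r-s+1$ values $x_\theta$ and $x_{\theta+e_i}$, $i>s$, determine $b_0,b_{s+1},\dots,b_r$. Each is taken at a uniform point. Thus $\HH(\wt x \mid \Xi_s,\theta) \geq \HH(S_r)-Ch$, whereas $\HH(\wt x \mid \Xi,\theta) \leq \HH(S_r)+Ch$. By the chain rule there is $j<s$ with
\[ \II(\wt b_{j+1};\wt x \mid \Xi_j,\theta) \leq Ch/s. \]

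Condition on $\Xi_j$ and on all coordinates of $\theta$ except $\theta_{j+1}$. Let $u=\wt b_{j+1}$, and let $z$ and $z+u$ be the values of $\wt x$ for $\theta_{j+1}=0$ and $1$. Apply Lemma \ref{bsg} with parameter $\sqrt s$, and condition on the resulting $U$ as well. Write $b$ for the first coordinate of $u$, and put $k=s^{1/4}=R^{1/32}$. On average over the conditioning,
\[ \ell(u;z)+\ell(X;b)+\ell(-2b;N) \leq Ch/k^2, \qquad \ell(u;u^{*k}) \leq Ch/k. \]
Here the second term is bounded by (L4) and the third by (L1). The last inequality follows from concavity and $\HH(u^{*k}) \leq \HH(z)+k\ell(u;z)$. By Markov's inequality we may fix a value of all the conditioning, lying in $\mathcal{S}$, for which these bounds hold and for which $\alpha_N(z)+\beta_N(z) \leq C\kappa$, as \eqref{abx} permits. Now $u$ and $z$ are ordinary random variables.

Take $X$ independent of $u$, and apply Lemma \ref{fr} to the channel from $X+b$ to $X$. This gives a variable $Y$ with entropy $O(h/k^2)$ given the seed, such that $b'=X+b-Y$ has the law of $b$. Extend $b'$ to a copy $u'$ of $u$, and set
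\[ \wt X=(Y,0)+u'-u, \]
with the seed as extra side information. This is a lift of $X$. Let $W=u^{*k}+(-u)^{*k}$. By (L3) we have $\ell(\pm\wt X;W) \leq Ch/k$. Since $-u=u-(2b,0)$, we also have $\ell(W;z+N) \leq Ch/k$. Hence $\ell(\wt S_n;z+N) \leq Cnh/k \leq C\kappa$, and \eqref{abmono} finishes the proof.
\end{proof}

Repeating the lemma makes the errors much smaller.

\begin{lemma}\label{capture}
Let $t_0 \leq t \leq \log^2 d$. Suppose that $X$ satisfies \eqref{growth} and that $\HH(X \mid 2X) \leq dt^4$. Put $m=t^{200}$ and $N=2S_{2^t}$. Then $X$ has a lift with
\[ \alpha_0(\wt S_m)+\beta_N(\wt S_m) \leq dt^{-300}. \]
\end{lemma}

\begin{proof}
Put $h=dt^5$, $s=\lfloor\sqrt t\rfloor$, $N_i=2S_{2^{is}}$, $J=1530$ and $i_j=2+j\lfloor s/2J\rfloor$. Let $R_j=\exp(128^{-j}t^{1/4})$. We show by induction on $j \leq J$ that there is a lift with
\[ \alpha_{N_1}(\wt S_{R_j}) \leq h\exp(-c_jt^{1/4}), \qquad \beta_{N_{i_j}}(\wt S_{R_j}) \leq ht^{-j/5}, \]
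where $c_j>0$ is a constant. The case $j=J$ implies the lemma. By \eqref{digits}, \eqref{growth} and the bound on $\HH(X \mid 2X)$, we have $\ell(S_{R_0};N_1) \leq h/2$. So the trivial lift serves for $j=0$.

Suppose that we have the $j$th lift, and write $R=R_j$. By \eqref{ab}, the decreasing sequence $\ell(\wt S_R;N_i)$, $i \geq i_j$, varies by at most $ht^{-j/5}$. So there is $i \in [i_j,i_{j+1})$ with
\[ \ell(\wt S_R;N_i)-\ell(\wt S_R;N_{i+1}) \leq \kappa:=Cht^{-j/5}/s. \]
Apply Lemma \ref{onestep} to $\wt X$, with $N=N_i$ and $N'=2S_{2^{(i+1)s-4}}$. Its first two hypotheses follow from \eqref{growth}, \eqref{ab} and the bound on $\alpha_{N_1}$. The third follows from \eqref{growth}, because $2\wt S_R=(2S_R,0)$ and $2^s$ exceeds every fixed power of $R$.

We obtain a further coordinate. Put $M=R_{j+1}$, and let $\xi$ be the new coordinate of the sum of length $M$, conditioned on the old sum $\wt S_M+N_1$. Since $M^2=R^{1/64}$ and $N_1^{*M}$ is a summand of $N_i$, we have $\HH(\xi^{*M}) \leq C\kappa$. Reduce the new coordinate modulo the subspace given by Lemma \ref{subspace}. The combined lift has its value of $\alpha_{N_1}$ increased by at most $ChM^{-c}$, and its value of $\beta_{N_i}$ is at most $C\kappa\log M \leq ht^{-(j+1)/5}$.
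\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
A \emph{model} is any triple $(G',\pi,X)$ with $G'$ finitely generated, $\pi:G' \to G$ a homomorphism and $X$ a variable in $G'$. For each power of two $t \leq \log^2 d$ put
\[ g_t=\HH\big(T_{t^2}(S_{t^{200}})\big)-\HH(X). \]
Then $0 \leq g_t \leq Ct^{202}\ell(X;X)$ by \eqref{digits}. For a small absolute constant $\eta$, define
\[ \tau=\ell(X;X)+\eta\Big\{\ell(\UU_A;\pi X)+\ell(\pi X;\UU_A)-\sum_t t^{-203}g_t\Big\}. \]
This is at least $\eta$ times the left side of \eqref{close}, and the model $X=\UU_A$ has $\tau \leq 2d$.

Take a model within $1$ of the infimum of $\tau$. Fix its group and homomorphism, and a finite set which supports its variable and is invariant under the torsion subgroup. The random measures on this set form a compact space, on which $\tau$ is continuous. Among the minimisers on this space choose $X$ to be invariant under a finite subgroup $H_0$ which is as large as possible. Then \eqref{close} holds. We now make three comparisons.

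\emph{Regularity.} Add $X+N$ and the side information of $N$ to that of $X$. This lowers $\HH(X)$ by $\ell(X;N)$, and lowers $\HH(X^{*2})$ by at least $\ell(X^{*2};N^{*2})$. The expression in braces increases by at most $5\ell(X;N)$, since $g_t$ involves $2t^{202}$ copies of $X$. Minimality gives $\ell(X^{*2};N^{*2}) \leq (1+5\eta)\ell(X;N)$. So $X$ is regular, and Proposition \ref{key} applies to it.

\emph{Torsion.} For the rest of the proof work in $\overline G=G'/H_0$. This does not change $\ell(X;X)$, the $g_t$, the indices in \eqref{stable} or the estimates of Proposition \ref{key}. We claim that now
\begin{equation}\label{torsion} \HH(X \mid 2X) \leq Cd. \end{equation}
For a subgroup $F$ of the $2$-torsion $\overline G[2]$, let $\xi_F$ be $X$ conditioned on $X \bmod F$, translated into $F$. Put $\delta(F)=\ell(\xi_F;\xi_F)$ and $\nu(F)=\ell(\UU_F;X)=\log|F|-\HH(\xi_F)$. By the chain rule, replacing $X$ by $X+\UU_F$ lowers $\ell(X;X)$ by at least $\delta(F)$. In particular $\delta(F) \leq Cd$. Proposition \ref{pfr}(a) gives $F' \leq F$ with
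\[ \nu(F') \leq C\delta(F), \qquad \log|F'| \geq \log|F|-\nu(F)-C\delta(F). \]
Choose $F$ to maximise $\log|F|-2\nu(F)$. Comparison with $F'$ gives $\nu(F) \leq C\delta(F)$. Replacing $X$ by $X+\UU_F$ then changes $\tau$ by at most $3\eta\nu(F)-\delta(F) \leq 0$, so $F=0$ by the choice of $H_0$. The maximum is therefore zero. Applying the last display to $\overline G[2]$ gives \eqref{torsion}.

\emph{Unwrapping.} Fix a power of two $t \in [t_0,\log^2 d]$. Put $m=t^{200}$, $\eps=dt^{-300} \geq 1$ and $T=T_{t^2-1}(S_m)$. If $M$ is a fixed power of $t$, then $\HH(T^{*M} \mid 2T^{*M}) \leq dt^3$ by \eqref{digits}, \eqref{growth} and \eqref{torsion}. Apply Lemma \ref{subspace} to $T$ conditioned on $2T$. We get $F \leq \overline G[2]$ with $\log|F| \leq dt^4/2$ such that, for a complement $F^\circ$ of $F$ in $\overline G[2]$,
\[ \HH(T \bmod F^\circ) \geq \HH(T)-\eps. \]

Write $\overline G$ as a product of cyclic groups, and double the order of each finite factor of even order. This gives a cover of $\overline G$. The map which sends $x$ to twice any preimage of $x$ is injective, and it carries $\overline G[2]$ onto the kernel of the cover. Let $G^\sharp$ be the quotient of the cover by the image of $F^\circ$. It covers $\overline G$ with kernel of order $|F|$. Let $X^\sharp$ be a uniformly chosen preimage of $X$, and mark its sums in the same way. Then $2T^\sharp$ and $T \bmod F^\circ$ determine each other.

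Apply Lemma \ref{capture} to $X^\sharp$, and write $\wt S_m=(S_m^\sharp,L)$ and $N=2S^\sharp_{2^t}$. By \eqref{ab},
\[ \HH(L) \geq \ell(S_m^\sharp;N)-\eps \geq \log|F|+\ind(S_m,S_{2^t})-\eps. \]
Since $T_{t^2}(\wt S_m)=\wt S_m+(2T^\sharp,0)$, its entropy is at least
\[ \HH(L)+\HH(2T^\sharp) \geq \log|F|+\ind(S_m,S_{2^t})+\HH(T)-2\eps. \]
This should be compared with $\HH(T_{t^2}(S_m))=\ind(S_m,T)+\HH(T)$.

Passing from $X$ to $\wt X$ raises each entropy occurring in $\ell(X;X)$ or in one of the $g_{t'}$ by at least $\log|F|$. By the bound on $\alpha_0$, it raises $\HH(X)$ and $\HH(X^{*2})$ by at most $\log|F|+\eps$. Take the fibre product with $G'$ over $\overline G$, and choose preimages uniformly. This turns $\wt X$ into a model with the same image $\pi X$. Its value of $\tau$ exceeds that of $X$ by at most
\[ C\eps-\eta t^{-203}\big(\ind(S_m,S_{2^t})-\ind(S_m,T)\big). \]
This quantity is at least $-1$, so $\ind(S_m,S_{2^t}) \leq \ind(S_m,T)+Cd/t^2$.

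By \eqref{indmono} and Proposition \ref{key} we have $\ind(S_m,T) \leq \ind(S_m,S_{2^{2t}})+Cd/t^2$. This proves \eqref{stable} for $t'=2t$ and $m=t^{200}$. For $n<n'$ the difference
\[ \ind(S_m,S_n)-\ind(S_m,S_{n'})=\HH(S_{n'})-\HH(S_n)-\ell(2S_{n'-n};S_m+2S_n) \]
increases with $m$. So the same bound holds for smaller $m$, and summing over powers of two gives \eqref{stable}.
\end{proof}

\section{A covering argument.}\label{sec5}

We now prove Theorem \ref{main}. Take $G',\pi,X$ from Proposition \ref{model}.

We first return from variables to sets. Let $\mu$ be a value of the random law of $X$, and let $X_\mu$ have law $\mu$. Write $D_n(\mu,x)$ for the Kullback--Leibler divergence of $x+S_n$ from $X_\mu+S_n$, averaged over the side information of $S_n$. Its mean over $\mu$ and $x \sim \mu$ is $\ell(X;S_n)$. By \eqref{growth}, the sum of $\sqrt n\,D_n(\mu,x)$ over powers of two $n$ has mean $O(d)$. So we can choose $\mu$ with $\ell(X;X_\mu) \leq Cd$, and a finite set $A'$ with $\mu(A') \geq 1/2$ on which this sum is $O(d)$.

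Let $X_1$ be $X_\mu$ conditioned to lie in $A'$. By (L4) we have $\ell(X;X_1) \leq Cd$, and so $\log|A'| \geq \HH(X)-Cd$. By \eqref{close} we also have $\ell(\UU_A;\pi X_1) \leq Cd$, that is, $\HH(\UU_A \mid \UU_A+\pi X_1) \geq \log|A|-Cd$. Hence for some $g \in G$
\begin{equation}\label{meet} |A \cap (g-\pi A')| \geq e^{-Cd}|A|. \end{equation}

Put $A_1=A'-A'$, and write $kA_1$ for its $k$-fold sumset. Mutual information is at most the mean divergence from any fixed law, so every variable $y$ on $A'$ has $\ell(y;S_n) \leq Cd/\sqrt n$. By (L3), every variable $y$ on $kA_1$ satisfies
\begin{equation}\label{worst} \ell(y;S_n) \leq Cd\,k^{3/2}n^{-1/2} \qquad (n \geq 2k). \end{equation}
Taking $y$ uniform and $n=2k^3$ gives $|kA_1| \leq (2k)^{Cd}|A'|$.

The next lemma is the usual Fourier argument for sets of polynomial growth; compare \cite{rect,sanders2}.

\begin{lemma}\label{bohr}
There is a set $\Gamma$ of characters of $G'$ such that $|\arg\gamma(a)| \leq Cd^{-8}$ for all $a \in A_1$ and $\gamma \in \Gamma$, and such that $x \in d^{13}A_1$ whenever $|\arg\gamma(x)| \leq 1$ for all $\gamma \in \Gamma$.
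\end{lemma}

\begin{proof}
There is $k \leq d^{10}$ with $|(k+1)A_1| \leq (1+d^{-8})|kA_1|$. Let $\nu$ be the uniform measure on $kA_1$, and let $\Gamma=\{\gamma:|\widehat\nu(\gamma)| \geq 1/2\}$. Then $|1-\gamma(a)| \leq 4d^{-8}$ for $a \in A_1$ and $\gamma \in \Gamma$. If $x$ is as in the statement and $s=\lceil d^2\rceil$, then
\[ \nu^{*2s}(x) \geq \frac12\int|\widehat\nu|^{2s}-2\int_{\gamma \notin \Gamma}|\widehat\nu|^{2s} \geq \frac{1}{2|skA_1|}-\frac{8 \cdot 4^{-s}}{|kA_1|}>0. \qedhere \]
\end{proof}

Let $\Lambda \leq G' \times \R^\Gamma$ be generated by the points $(a,(\arg\gamma(a))_\gamma)$ with $a \in A_1$. A bar will denote the image in $\Lambda \otimes \R$. By Ruzsa's covering lemma, $2A_1$ is covered by $e^{Cd}$ translates of $A_1$ by elements of $2A_1$. The arguments are additive on $3A_1$, so $\overline{A}_1$ has doubling at most $e^{Cd}$. By Proposition \ref{pfr}(b) and another covering, it meets at most $e^{Cd}$ cosets of a subspace of dimension $O(d)$.

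Let $A_2$ consist of those $a \in A_1$ for which $\overline a$ lies in this subspace. Then $A'$ is covered by $e^{Cd}$ translates of $A_2$. Let $E$ be the real span of $\overline{A}_2$, and let $D=O(d)$ be its dimension. Put
\[ B=\lceil 200C_1\log d\rceil, \qquad p=\frac{1}{400C_1}, \qquad Q=\Big\{\sum_{a \in A_2}\lambda_a\overline a : \lambda_a \geq 0,\ \sum\lambda_a^p \leq 1\Big\}. \]
Then $Q$ is the unit ball of a $p$-norm on $E$, and $2^{pB} \leq d$. In the next lemma an element of $\Lambda$ stands for its first coordinate whenever an entropy is taken.

\begin{lemma}\label{count}
Every variable $y$ in $\Lambda$ with $\overline y \in Q-Q$ satisfies $\ell(y;X) \leq Cd$.
\end{lemma}

\begin{proof}
Write $\overline y=\sum\lambda_a\overline a$ with $\lambda_a \geq 0$ and $\sum\lambda_a^p \leq 2$. Let $y_0=\sum\lfloor\lambda_a\rfloor a$. For $b \geq 1$ let $y_b$ be the sum of those $a$ for which the $b$th binary digit of $\lambda_a$ after the point is one. Then $y_b$ is a sum of $O(2^{pb})$ elements of $A_1$. For $b \leq B$ write
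\[ 2^by=\sum_{j \leq b}2^{b-j}y_j+\rho_b. \]
The $\R^\Gamma$-coordinate of an element of $\Lambda$ is a linear function of its image in $\Lambda \otimes \R$, and the fractional parts of the $2^b\lambda_a$ sum to at most $2 \cdot 2^{pb} \leq 2d$. So Lemma \ref{bohr} gives $\rho_b \in d^{13}A_1$.

Let $M_j=(2j+2)^{152}$. Using independent copies, put
\[ W_b=\sum_{j \leq b}2^{b-j}S_{M_j}, \qquad Y_b=2^by+W_b. \]
We first show that
\begin{equation}\label{top} \HH(Y_B) \leq \HH(W_B)+Cd. \end{equation}
Let $b_0$ be a large constant. For $b_0 \leq b<B$, apply \eqref{worst} and Proposition \ref{key} with $n=2^{4pb}$. This gives
\[ \ell\big(y_b;T_{\lceil b/2\rceil}(S_{b^{150}})\big) \leq Cd/b^2. \]
The same holds for $y_B+\rho_B$ with $b=B$, on taking $n=d^{50}$. For $b<b_0$ we have $\ell(y_b;S_1) \leq Cd$. Multiply the $b$th absorbing variable by $2^{B-b}$ and add. The result is a summand of $W_B$, so (L3) gives \eqref{top}.

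Next we compare the increments
\[ \HH(Y_b)-\HH(Y_{b-1})=\ind(S_{M_b},Y_{b-1}), \quad \HH(W_b)-\HH(W_{b-1})=\ind(S_{M_b},W_{b-1}). \]
Let $t'$ be the largest power of two not exceeding $\log^2 d$. Then $2^{t'}$ exceeds any fixed power of $d$. So $\ell(Y_{b-1};S_{2^{t'}}) \leq 1$, by (L3), \eqref{growth} and \eqref{worst}. By \eqref{indmono},
\[ \ind(S_{M_b},Y_{b-1}) \geq \ind(S_{M_b},S_{2^{t'}})-1. \]

Now $T_{\lfloor b/2\rfloor}(S_{b^{150}})$ is a summand of $W_{b-1}$. If $b \geq b_0$, Proposition \ref{key} therefore provides a power of two $t \in [t_0,t']$, comparable with $b$, such that $M_b \leq t^{200}$ and $\ell(S_{2^t};W_{b-1}) \leq Cd/b^2$. If $b<b_0$, a large constant $t$ has the same properties. By \eqref{indmono} and \eqref{stable},
\[ \ind(S_{M_b},W_{b-1}) \leq \ind(S_{M_b},S_{2^t})+Cd/b^2 \leq \ind(S_{M_b},S_{2^{t'}})+Cd/b^2. \]
Summing over $1 \leq b \leq B$ and using \eqref{top}, we obtain
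\[ \ell(y;S_{M_0})=\HH(Y_0)-\HH(W_0) \leq Cd+\sum_{b \leq B}\big(1+Cd/b^2\big) \leq Cd. \]
Since $M_0$ is a constant, the lemma follows from (L2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{mell} to $Q$, obtaining an ellipsoid $\mathcal{E} \subseteq E$. Let $P \subseteq G$ be the image of $\{y \in \Lambda:\overline y \in 2\mathcal{E}\}$ under the first coordinate followed by $\pi$. The preimage of $E$ in $\Lambda$ is the product of $\Z^D$ and a finite group. Thus
\[ P=H+\phi(2\mathcal{E} \cap \Z^D) \]
for some finite subgroup $H$ and homomorphism $\phi$.

The body $2\mathcal{E}$ is covered by $e^{Cd}$ translates of $Q$. By Lemma \ref{count}, every variable $y$ with $\overline y \in 2\mathcal{E}$ therefore has $\ell(y;X) \leq Cd$. Choose $y$ so that $\pi y$ is uniform on $P$. Then
\[ \log|P| \leq \log|A|+\ell(\pi y;\pi X)+\ell(\pi X;\UU_A) \leq \log|A|+Cd. \]

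In the other direction, $Q$ contains $\overline{A}_2$ and is covered by $e^{Cd}$ translates of $\mathcal{E}$. So $\pi A'$ is a union of $e^{Cd}$ sets whose difference sets lie in $P$. By \eqref{meet} there is $A'' \subseteq A$ with $|A''| \geq e^{-Cd}|A|$ and $A''-A'' \subseteq P$. Ruzsa's covering lemma now covers $A$ by $Ke^{Cd}$ translates of $P$.

It remains to bound the size of $P$, as opposed to its cardinality. Use the Euclidean norm defined by $\mathcal{E}$, and replace $2\mathcal{E}$ by the symmetric convex body
\[ \{x \in 2\mathcal{E}:|x| \leq |x-v| \text{ for all } v \in \phi^{-1}(H)\}. \]
Its integer points are shortest elements of their cosets of $\phi^{-1}(H)$, and $P$ is unchanged. A coset has at most $2^D$ shortest elements, because two which are congruent modulo $2\phi^{-1}(H)$ have a shorter midpoint in the same coset. The size is therefore at most $2^D|P| \leq e^{Cd}|A|$. As $d=O(\log K)$, the theorem follows.
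\end{proof}

\section{Further remarks.}

The constant $C$ in Theorem \ref{main} is effective but very large. Most of its size comes from the choice of $k_1$ in Lemma \ref{improve}, which is of tower type in the constant $n$.

The proof does not place the progression inside a bounded sumset of $A$. It therefore leaves open the polynomial Bogolyubov conjecture, even in $\F_2^n$; recent bounds for that problem are in \cite{fei,hkl,prs}. In our setting one may ask the following.

\begin{question}
Is there an absolute constant $k$ such that, whenever $|A+A| \leq K|A|$ and $K \geq 2$, the set $kA-kA$ contains a convex coset progression of dimension $O(\log K)$ with at least $K^{-O(1)}|A|$ elements?
\end{question}

\end{document}
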